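# The Finkelberg–Ginzburg–Travkin conjecture for smooth affine spherical varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Borel zero moment level of every hyperspherical variety is Lagrangian, and we compute the associated Weyl group representation. For every smooth affine spherical variety $X$ with $T^*X$ hyperspherical, we prove that relative Langlands duality twists this representation by the sign character. We also show that the dual of $T^*X$ exists and is hyperspherical, and we prove the Kapon–Shtotland conjecture on Borel orbits. No case of the relative Satake conjecture is used.

## 1. Introduction

Let $G\supset B\supset T$ be a connected complex reductive group, a Borel subgroup and a maximal torus. Let $W$ be the Weyl group and $G^\vee$ the dual group. For a Hamiltonian $G$-variety $M$ with moment map $\mu$, and $\eta\in\mathfrak t^*$, put $\Lambda_\eta=\mu^{-1}(\eta+\mathfrak b^\perp)$.

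If $\Lambda_0$ is Lagrangian, its irreducible components index a basis of
$$\mathcal H(M)=H^{BM}_{top}\big(M\times_{\mathfrak g^*}T^*(G/B)\big).$$
This space carries the Springer action of $W$, which we normalize by $\mathcal H(\mathrm{pt})=\mathrm{sgn}$.

**Conjecture** ([FGT]; the sign is due to Shtotland, see [BFT, Conjecture 1.6.1]).

- (a) If $M$ is hyperspherical, then $\Lambda_0$ is Lagrangian.
- (b) If $M^\vee$ is dual to $M$ in the sense of [BZSV], then $\mathcal H(M^\vee)\cong\mathcal H(M)\otimes\mathrm{sgn}$.

**Previous results.** Finkelberg, Ginzburg and Travkin checked (a), and the equality of dimensions in (b), for equivariant slices and basic classical Lie superalgebras. Shtotland [Sh] treated $GL_{2n}/Sp_{2n}$. Kapon and Shtotland [KS] described $\mathcal H(T^*X)$ combinatorially and proved (b) for two families. Braverman, Finkelberg and Travkin [BFT] deduced (b), under further assumptions, from the relative derived Satake conjecture. That conjecture is known for particular families, such as the linear periods of [CDMN]. For simple groups, Tang, Wan and Zhang [TWZ] tabulated the dual pairs.

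### The dual variety

Throughout, $X$ is a smooth affine spherical $G$-variety whose open $B$-orbit $X^\circ$ has connected stabilizers. This is the condition for $T^*X$ to be hyperspherical. By Luna's slice theorem $X=G\times^HN_0$, with $H$ reductive and $N_0$ an $H$-module.

We recall the construction of [BZSV, §4]. Let $\mathfrak a_X\subset\mathfrak t^*$ be spanned by the weight lattice of $X$, and let $\Xi$ be the dual lattice. The dual group $G_X^\vee\subset G^\vee$ has weight lattice $\Xi$, and its Weyl group is the little Weyl group $W_X$. It commutes with a principal $\mathfrak{sl}_2$-triple $(e,h,f)$ of the Levi subgroup $L(X)^\vee$ [KnS].

Each $B$-stable prime divisor $D$ defines $v_D\in\Xi$. Call $X$ *free* if the $v_D$ form part of a basis of $\Xi$. A color is of *even sphere type* if it meets $PX^\circ$ for a standard parabolic $P$ such that $PX^\circ/R(P)$ is $SO_{2n+1}/SO_{2n}$ ($n\ge1$) or $G_2/SL_3$. For free $X$ put
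$$S_X=\bigoplus_\lambda V_\lambda\ \oplus\bigoplus_{D\ G\text{-stable}}\big(V_{v_D}\oplus V_{v_D}^*\big).$$
Here $V_\lambda$ is the irreducible $G_X^\vee$-module of extremal weight $\lambda$. The first sum is over the maximal elements of the set of dominant $W_X$-translates of colors of even sphere type.

In general one chooses a central extension $\tilde G$ of $G$ by a torus $T_1$ and a free $\tilde G$-variety $\tilde X$ that is a $T_1$-torsor over $X$. Then $S_X$ is the restriction of $S_{\tilde X}$.

Conjecture 4.3.16 of [BZSV] says that $S_X$ is symplectic. Granting it, the dual of $T^*X$ is
$$M^\vee=G^\vee\times^{G_X^\vee}\big(S_X\oplus(\mathfrak g_X^{\vee\perp}\cap\mathfrak g^\vee_e)\big).$$

### Results

A *branch* of $M$ is a pair $c=(S_c,Z_c)$. Here $S_c\subset T$ is a subtorus, $\mathfrak a_c=\mathfrak s_c^\perp\subset\mathfrak t^*$, and $Z_c$ is an irreducible component of $M^{S_c}\cap\mu^{-1}(\mathfrak a_c)$ that dominates $\mathfrak a_c$. The group $W$ acts on the set $\mathrm{Br}(M)$ of branches, with stabilizers $W_c$.

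**Theorem A.** For every hyperspherical $M$, all nonempty $\Lambda_\eta$ are Lagrangian, and
$$\mathcal H(M)\cong\bigoplus_{c\in \mathrm{Br}(M)/W}\mathrm{Ind}_{W_c}^W\varepsilon_c ,$$
where $\varepsilon_c$ is the sign character defined in §2.

**Theorem B.** For every $X$ as above:

1. $S_X$ is symplectic and is a sum of minuscule modules. The variety $M^\vee$ is hyperspherical, with generic stabilizer $(T/T_H)^\vee$. Moreover $M^\vee/\!/G^\vee\cong\mathfrak t_H/W_H=\operatorname{Spec}H_G^*(X)$.
2. There is a bijection $B\backslash X\to\mathrm{Br}(M^\vee)$, equivariant for Knop's action of $W$. It sends an orbit whose weights span $\mathfrak a\subset\mathfrak t^*=\mathfrak t^\vee$ to a branch whose torus has Lie algebra $\mathfrak a$.
3. $\mathcal H(M^\vee)\cong\mathcal H(T^*X)\otimes\mathrm{sgn}$.

**Corollary C** ([KS, Conjecture 1.10]). If $M^\vee=T^*X^\vee$, there is a $W$-equivariant bijection $B\backslash X\to B^\vee\backslash X^\vee$. The ranks of corresponding orbits add up to $\operatorname{rk}G$, and the types G and T2 are interchanged.

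Thus (a) is proved in full, and (b) is proved for all hyperspherical cotangent bundles. We do not prove (b) for Whittaker-twisted cotangent bundles, unless they are dual to untwisted ones.

**Method.** Theorem A comes from a point count. For Theorem B we attach to $X$ one virtual character $\tau$, which governs the Borel orbits starting from the open one (§4). We identify $\tau$ with the tangent character of $M^\vee/G^\vee$ (§5), and then compare stabilizers (§6).

The use of $T^*X$ and of torus fixed points to study Borel orbits goes back to Knop [Kn] and Ressayre [Re]. The point count is in the spirit of Lusztig [Lus]. Section 5 is guided by the weights in the $L$-functions of [Sa] and [SW].

**Notation.** We identify $\mathfrak g$ with $\mathfrak g^*$. Subspaces of $\mathfrak t$, $\mathfrak t^*$ and their subquotients are always rational, and "generic" means very general. We write $W(E)$ for the pointwise stabilizer of $E$, and $\pi:M\to\mathfrak c_M=M/\!/G$ for the quotient map.

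Characters of tori are written with the zero weight deleted, and $[x]$ denotes the pair of weights $\pm x$. For $\tau=\sum n_x[x]$ and a subspace $F$, put
$$m_\tau(F)=\sum_{x\in F}n_x,\qquad \tau/F=\sum_{x\notin F}n_x[x\bmod F],\qquad \mathrm{Pf}(\tau)=\pm\prod x^{n_x}.$$
Call $F$ *tight* if $m_\tau(F)=\dim F$.

## 2. The character formula

Let $H\subset G$ be reductive, let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple commuting with $H$, and let $N$ be a symplectic $H$-module. The associated *model space* is
$$M=G\times^HV,\qquad V=N\oplus(\mathfrak h^\perp\cap\mathfrak g_e),\qquad \mu[1,v+y]=f+\mu_N(v)+y .$$
Give $N$ weight $1$, and give the $h$-eigenspace of eigenvalue $j$ in $\mathfrak g_e$ weight $j+2$. An invariant of degree $k$ on $\mathfrak g^*$ then pulls back to a function of weight $2k$. Every hyperspherical variety is a model space [BZSV, Theorem 3.6.1].

Let $S\subset T$ be a subtorus and $L=C_G(S)$. Each connected component $Y$ of $M^S$ is a model space for $L/S$. We call it a *fixed component* and put
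$$\mathrm{ex}(Y)=\dim Y-\dim L/S-\operatorname{rk}L/S .$$

Choose $T_H\subset T$. Up to $W$, every fixed component is $Y_F=L\times^{H\cap L}V^S$, where $S\subset T_H$ is the subtorus annihilated by some $F\subset\mathfrak t_H^*$. We have $\mathrm{ex}(Y_0)=\dim N^{T_H}+\dim\mathfrak l_e-\operatorname{rk}G$. So $\mathrm{ex}(Y_0)\le0$ exactly when
$$N^{T_H}=0\quad\text{and}\quad e\text{ is regular in }C_G(T_H).\tag{1}$$
If (1) holds, counting weights gives
$$\mathrm{ex}(Y_F)=2\big(m_\sigma(F)-\dim F\big),\qquad \sigma=\operatorname{ch}V-\operatorname{ch}\mathfrak h.\tag{2}$$

For a branch $c$, let $Y_c$ be the component of $M^{S_c}$ containing $Z_c$. Let $\sigma_c$ be the $S_c$-character $\operatorname{ch}T_zM-\operatorname{ch}\mathfrak g$, for $z\in Z_c$. Let $\varepsilon_c(w)$ be the sign by which $w\in W_c$ acts on $\mathrm{Pf}(\sigma_c)$.

**Theorem 2.1.** For a model space $M$ the following are equivalent:

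- (i) $M$ is coisotropic;
- (ii) $\mathfrak c_M\to\mathfrak t^*/W$ is finite;
- (iii) $\mathrm{ex}(Y)\le0$ for all fixed components $Y$;
- (iv) all nonempty $\Lambda_\eta$ are Lagrangian.

These conditions pass to fixed components. When they hold, a component $Y$ of $M^S$ contains a branch with torus $S$ if and only if $\mathrm{ex}(Y)=0$, and
$$\operatorname{tr}(w,\mathcal H(M))=\sum_{wc=c}\varepsilon_c(w).$$

This implies Theorem A.

*Proof.* Call $Y$ *dominant* if its moment map to $(\mathfrak l/\mathfrak s)^*$ is dominant. This says exactly that $Y$ contains a branch with torus $S$. Let (iii′) be condition (iii) for dominant $Y$ only.

*(i)⇒(ii).* The fibres in (ii) are finite unions of symplectic leaves, by the usual stratification of Hamiltonian reductions. Under (i) the Poisson bracket on $\mathfrak c_M$ vanishes, so the fibres are finite. The grading then gives (ii).

*(ii)⇒(iii′).* The map $M^S/\!/L\to M/\!/G$ is finite [Lu1], so (ii) passes to $Y$. If $Y$ is dominant, its moment map is smooth over a generic $\eta\in\mathfrak s^\perp$. The fibre therefore consists of closed $T/S$-orbits with finite stabilizers. There are finitely many of them by (ii), so $\mathrm{ex}(Y)=0$.

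The implication (iv)⇒(i) is [FGT, Proposition 2.1.1]. We prove (iii′)⇒(iv) below. Granting this, assume (ii), so that (iv) holds for every $Y$. The union of the $\Lambda_\eta$ in $Y$ has dimension at least
$$\dim Y-\dim L/(B\cap L)=\tfrac12(\dim Y+\mathrm{ex}(Y))+\dim\mathfrak s^\perp .$$
Hence $\mathrm{ex}(Y)\le0$, and equality forces $Y$ to be dominant.

*A point count.* Spread out and reduce to a large finite field $\mathbb F_q$ of large characteristic. Fix $w\in W$, the twisted torus $T_w$, and a nontrivial additive character $\chi$. Put $r=\operatorname{rk}G$. All sums are over rational points.

For $\xi\in\mathfrak t_w$, let $R_\xi$ be the Deligne–Lusztig induction of the delta function at $\xi$. It equals the Green function $Q^{G_\xi}_{T_w}(n)$ on conjugates of $\xi+n$, for $n\in\mathfrak g_\xi$ nilpotent, and it vanishes elsewhere. Fourier transform commutes with this induction [Le]:
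$$R_\eta(y)=\epsilon_G\epsilon_{T_w}\,q^{-(\dim G+r)/2}\sum_{\xi\in\mathfrak t_w,\ x\in\mathfrak g}\chi(\langle x,y\rangle-\langle\xi,\eta\rangle)R_\xi(x).\tag{3}$$
Here $\epsilon_G=(-1)^{\mathbb F_q\text{-rank of }G}$. Define
$$a_M(\eta)=q^{-\frac12\dim M-\dim G/B}\sum_{m\in M}R_\eta(\mu(m)),\qquad \vartheta_M(x)=q^{-\frac12\dim M}\sum_{m\in M}\chi\langle\mu(m),x\rangle .$$

Take the subspaces $0$, $\mathfrak t$, $\mathfrak t_H$, the kernels of the roots, and the kernels of the weights of $N$. Let $\mathcal A$ be the finite family they generate under $W$ and intersection. Given $\xi$, let $\mathfrak s$ be the smallest member of $\mathcal A$ containing it. Then $G_\xi=C_G(S)=L$ and $M^\xi=M^S$. Every $\mathfrak s_c$ belongs to $\mathcal A$. We claim that
$$\vartheta_M(\xi+n)=\sum_Y\epsilon_Y\vartheta_Y(n).\tag{4}$$
The sum is over the rational components of $M^S$, and $\epsilon_Y$ is the sign by which $w$ acts on the Pfaffian of the normal character of $Y$.

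To see this, use the description of $M$ by Whittaker induction [BZSV, §3.4]. It is an affine bundle over $G\times^J\tilde N$, whose fibres are translates of $\mathfrak j^\perp$. Here $J=HU$ with $U$ unipotent, and $\tilde N$ is a symplectic vector space with an affine Hamiltonian action of $J$.

Summing along the fibres leaves only the zeros of $x=\xi+n$ on $G/J$, and these lie in $(G/J)^S$. Over such a point, $\langle\mu,x\rangle$ is an $S$-invariant function of degree at most two on $\tilde N$. It is the sum of its restriction to $\tilde N^S$ and a nondegenerate quadratic form of discriminant $\det\xi$ on the moving part. The normalized Gauss sum of this form is the sign of $w$ on the Pfaffian of the moving part. The rest of the normal bundle of $Y$ has the form $E\oplus E^*$ and contributes no sign. This proves (4).

Now apply (3) for $G$, then (4), then (3) for $L$. We obtain
$$a_M(\eta)=q^{-r}\sum_{\xi\in\mathfrak t_w}\chi(-\langle\xi,\eta\rangle)\,u_L\sum_Y\epsilon_G\epsilon_L\epsilon_Y\sum_{\eta'\in\mathfrak s^\perp}a_Y(\eta'),\tag{5}$$
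where $u_L=q^{\dim L-\dim G}|G(\mathbb F_q)|/|L(\mathbb F_q)|$ tends to $1$ as $q\to\infty$.

*(iii′)⇒(iv).* Take $w=1$. Up to a factor tending to $1$, we have $a_M(\eta)=q^{-\dim M/2}|\Lambda_\eta(\mathbb F_q)|$. By induction on the rank, $a_Y$ is uniformly bounded whenever $S\ne1$. So the terms of (5) with $\xi\neq0$ have bounded sum.

The term $\xi=0$ does not depend on $\eta$. By (iii′), $a_M(\eta)$ is bounded for $\eta$ in a dense open set. Hence it is bounded for all $\eta$, and $\dim\Lambda_\eta\le\frac12\dim M$. As $\Lambda_\eta$ is coisotropic [CG, Theorem 1.5.7], it is Lagrangian.

*The character.* By the trace formula and Springer's description of Green functions, $a_M(0)\to\operatorname{tr}(w,\mathcal H(M))$. By (iv), all the $a_Y$ are bounded. So only pairs $(\xi,\eta')$ in dense open subsets of the spaces $\mathfrak s\times\mathfrak s^\perp$ contribute to the limit of (5).

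For such $\eta'$, the function $R_{\eta'}$ on $\mathfrak l$ is the indicator function of a regular semisimple orbit. By Lang–Weil, $q^{-\dim\mathfrak s^\perp}\sum a_Y(\eta')$ tends to the number of $w$-fixed branches in $Y$ with torus $S$. Finally, $\epsilon_G\epsilon_L$ is the sign of $w$ on the Pfaffian of $\mathfrak g/\mathfrak l$. So $\epsilon_G\epsilon_L\epsilon_Y=\varepsilon_c(w)$. ∎

## 3. Branches and local models

Let $M$ be a coisotropic model space. For generic $z\in Z_c$, put $K_c=G_z$ and $T_c=T_z$. We saw that $C_G(S_c)z$ is closed, so $Gz$ is closed by Luna's criterion [Lu1]. The centralizer of $S_c$ in $K_c$ is $T_c$, and $T_c^\circ=S_c$.

Suppose $Gm$ is closed and $\mu(m)$ has semisimple part $\eta\in\mathfrak t^*$. Put $K=G_m$. By the cross-section and symplectic slice theorems [Lo, §2.3], a saturated analytic neighbourhood of $Gm$ is induced from one in a model space $G_\eta\times^KV$, with moment map shifted by $\eta$. We call this the *local model*. It is coisotropic by condition (ii). Since $m$ lies in a fixed component for a maximal torus of $K$, we have $\eta\perp\mathfrak t_K$.

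Suppose moreover that $K$ is connected and $\eta$ is generic in a subspace $\mathfrak z$. Then $K$ lies in the connected subgroup $G'\subset G_\eta$ with Lie algebra $\mathfrak z^\perp$, and $V=\mathfrak z\oplus V'$. We call $G'\times^KV'$ the *reduced* local model.

**Lemma 3.1.**

1. The generic fibre of $Z_c\to\mathfrak a_c$ is one $T$-orbit. Hence $c$ defines a finite map $\psi_c:\mathfrak a_c\to\mathfrak c_M$. The branches of the local model at $m$ are the branches $c$ with $\eta\in\mathfrak a_c$ and $\psi_c(\eta)=\pi(m)$.
2. The branches with given $(S_c,Y_c)$ form one $W(\mathfrak s_c)$-orbit. Those with given $(\mathfrak a_c,\psi_c)$ form one $W(\mathfrak a_c)$-orbit. Moreover $W_c\cap W(\mathfrak a_c)=N_{K_c}(S_c)/T_c$.
3. There is a *top* branch $t$, meaning one with $\psi_t$ surjective, and $\mathfrak c_M=\mathfrak a_t/W_t$. Every branch has a conjugate $c$ with $\psi_c=\psi_t|_{\mathfrak a_c}$. If $H$ is connected, $W_t$ acts on $\mathfrak a_t$ as a reflection group.
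4. Let $\eta$ be generic in $\mathfrak a\subset\mathfrak a_t$. There is a branch with $(\mathfrak a_c,\psi_c)=(\mathfrak a,\psi_t|_{\mathfrak a})$ if and only if the closed orbit over $\psi_t(\eta)$ has stabilizer of rank $\dim\mathfrak t^*/\mathfrak a$.
5. If all $T_c$ are connected, then all closed orbits have connected stabilizers.

*Proof.* (1) Replace $M$ by $Y_c$, so that $\mathfrak a_c=\mathfrak t^*$. The $T$-orbits over a generic point correspond to the points of $\mathfrak c_M$ above it. Let $\eta$ be generic on a prime divisor of $\mathfrak t^*$. By purity of ramification, it suffices to show that $\mathfrak c_M$ is locally $\mathfrak t^*$ or $\mathfrak t^*/W_\eta$ over $\eta$. In the local model, $\operatorname{rk}K\le1$.

If $K$ is finite, condition (1) says that the local model is a Whittaker space, with quotient $\mathfrak t^*/W_\eta$.

Otherwise $\mathfrak t_K=\mathbb C\theta$, $e=0$ and $V=\theta^\perp\oplus V'$. The normal graded curve $V'/\!/K$ has a coordinate of weight at least $2$. The function $\theta^2$, or $\theta$ if $G_\eta=T$, is a power of this coordinate. So the coordinate is $\theta$ or $\theta^2$, as required.

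The last assertion follows because a branch is determined by its fibre over a generic point near $\eta$.

(2) The first assertion follows from the irreducibility of $Y_c$. For the second, take generic points $z,z'$ of two such branches over the same $\eta$. Their orbits are closed, so $z'=gz$ with $g\in G_\eta$. By conjugacy of maximal tori in the stabilizer, we may assume that $g$ normalizes $S_c$. Then $g$ normalizes $C_{G_\eta}(S_c)=T$. The stabilizer formula follows in the same way.

(3), (4) The fixed component $Y_0$ of a local model contains a branch whose torus is maximal in $K$. This gives (4), and it shows that the images of the $\psi_c$ cover $\mathfrak c_M$. So one $\psi_t$ is surjective.

The argument of (2) shows that $\mathfrak a_t/W_t\to\mathfrak c_M$ is birational. It is finite, hence an isomorphism. For any $c$ and generic $\eta\in\mathfrak a_c$ we have $\psi_c(\eta)=\psi_t(w\eta)$ for some $w$, which gives the conjugacy statement.

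For the last assertion we use Panyushev's argument. The map $V\to\mathfrak c_M$ is equidimensional [Lo, Theorem 1.1]. The quotient of $\mathfrak a_t$ by the reflection subgroup is étale over $\mathfrak c_M$ outside codimension two, so its pullback to $V$ splits. For connected $H$, the ring $\mathbb C[V]^H$ is integrally closed in $\mathbb C[V]$. So this cover is trivial.

(5) Let $g\in G_m$ be semisimple, let $S$ be a maximal torus of $C_{G_m}(g)$, and let $C=C_G(\langle g,S\rangle)^\circ$. We may assume $g\in T\subset C$. The stabilizer of $m$ in $C/S$ is finite, so the moment map of $M^{\langle g,S\rangle}$ for $C/S$ is dominant. Thus $g$ fixes a generic point of a branch with torus $S$. Hence $g\in S\subset G_m^\circ$. ∎

Write $c'\le c$ if $S_c\subset S_{c'}$, $Y_{c'}\subset Y_c$, and the maps to $\mathfrak c_{Y_c}$ defined by $c'$ and $c$ agree on $\mathfrak a_{c'}$. This relation is transitive.

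## 4. Cotangent bundles

In this section $M=T^*X$. For a branch $c$ we have $Y_c=T^*X_c$, where $X_c$ is a component of $X^{S_c}$.

In any local model of $M$ or of $Y_c$, the module $\mathfrak g/\mathfrak k\oplus V$ has a $K$-stable Lagrangian subspace, and $\mathfrak g/\mathfrak k$ is orthogonal. This gives:

**(P)** Irreducible symplectic $K$-modules have even multiplicity in $V$. If $e=0$, then $N=N_1\oplus N_1^*$.

### Borel orbits

**Lemma 4.1.** There is a bijection $B\backslash X\to\mathrm{Br}(T^*X)$, equivariant for Knop's action, such that $\mathfrak a_{\mathcal O}$ is spanned by the weights of $\mathcal O$. This does not need the connectedness hypothesis.

*Proof.* Let $\mathfrak a$ be spanned by the weights of $\mathcal O$, and put $\mathfrak s=\mathfrak a^\perp$ and $L=C_G(S)$. Then $S$ is a maximal torus of $B_x$ for some $x\in\mathcal O$, and $\mathcal O^S$ is one $(B\cap L)$-orbit.

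The part $\Lambda_\eta(\mathcal O)$ of $\Lambda_\eta$ over $\mathcal O$ is nonempty exactly when $\eta\in\mathfrak a$. It is then an affine bundle over $\mathcal O$, and its $S$-fixed locus is irreducible and Lagrangian in $M^S$. For generic $\eta$, this locus is the product of the unipotent radical of $B\cap L$ with its intersection with $\mu^{-1}(\eta)$. These intersections sweep out one branch.

Conversely, if a generic point of $Z_c$ lies over $\mathcal O$, then $\mathfrak s_c\subset\mathfrak s$ and $\mathfrak a_c\subset\mathfrak a$. So $c$ is the branch just constructed.

Let $\alpha$ be a simple root and let a generic $z\in Z_c$ lie over $x$. The orbit of $s_\alpha c$ lies in $P_\alpha\mathcal O$ and has the same rank as $\mathcal O$. This settles equivariance in types G, T2 and N.

Let $\bar P_x$ be the image of $(P_\alpha)_x$ in $PGL_2$. In type T1 it is the image of $S$, so it is the diagonal torus, and $s_\alpha$ exchanges the two small orbits.

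In type U, the group $\bar P_x$ has a unique fixed point in $\mathbb P^1$, and it suffices to show that this point is $0$ or $\infty$. This is clear if $\alpha^\vee\in\mathfrak s$. Otherwise $\eta(\alpha^\vee)\neq0$. Since $\eta$ annihilates $\mathfrak g_x$, the nilpotent elements of $\operatorname{Lie}\bar P_x$ have zero diagonal, so they are triangular. ∎

By finiteness and continuity, $\pi$ is constant on $\Lambda_\eta(\mathcal O)$, with value $\psi_{\mathcal O}(\eta)$.

**Lemma 4.2.** All $T_c$ are connected. Hence all closed orbits in $M$ have connected stabilizers, $H$ is connected, and type N does not occur.

*Proof.* For top branches this is the hypothesis on $X$. We induct on $\dim S_c$.

If $c$ is not a top branch, the local model at a generic point of $Z_c$ has a nonzero tight subspace for $\sigma$, by (2). So it has a tight line. Let $S'\subset S_c$ be the subtorus annihilated by this line. By induction, the generic stabilizer on the corresponding fixed component is $S'$.

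The nonzero weights of $V^{S'}$ either form one pair, or form a four-dimensional module for a group of type $A_1$. In the second case (P) shows that this module is $\mathbb C^2\oplus\mathbb C^{2*}$. In both cases there are two $T_c$-eigenlines, with inverse characters $\nu^{\pm1}$, whose sum meets the generic orbits. Hence $\ker\nu=S'$. So the one-dimensional group $T_c/S'$ embeds in $\mathbb G_m$, and $T_c$ is connected.

Now apply Lemma 3.1(5). If $c$ had type N1 for $\alpha$, then $s_\alpha\in W_c\cap W(\mathfrak a_c)$. So $\alpha$ would be a root of $K_c\subset G_x$, and the type would be G. ∎

Put $W_c'=W_c\cap W(\mathfrak s_c)$. It is a reflection group, by Lemma 3.1(3) applied to $Y_c$. For $c'\le c$ with $\dim S_{c'}=\dim S_c+1$, let $\theta_{c'}$ generate $X_*(S_{c'}/S_c)$. Define a virtual character with weights in $X_*(T/S_c)$ by
$$\tau_c=\sum_{c'}[\theta_{c'}]-\sum_{s_\alpha\in W_c'}[\alpha^\vee].$$

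Let $\ell\subset\mathfrak t/\mathfrak s_c$ be a line with primitive vector $\theta$. The reduced local model of $Y_c$ at a generic point of $\ell^\perp$ has a group of rank one, connected $K$, and trivial generic stabilizer. By (1), (2) and (P), it is one of the following.

| type | $K$ | model | $\tau_c$ on $\ell$ |
|---|---|---|---|
| 0 | $1$ | $T^*\mathbb G_m$ | $0$ |
| Wh | $1$ | Whittaker space | $-[\alpha^\vee]$ |
| A | $\mathbb G_m$ | $T^*\mathbb C$ | $[\theta]$ |
| S | $SL_2$ | $T^*\mathbb C^2$ | $[\theta]$, with $\theta=\alpha^\vee$ |
| T | $\mathbb G_m$ | $T^*(PGL_2/\mathbb G_m)$ | $2[\theta]-[2\theta]$, with $2\theta=\alpha^\vee$ |

In type S, the reflection $s_\alpha$ exchanges two top branches and fixes the lower branch. In type T it fixes the top branch and exchanges two lower branches.

**Lemma 4.3.**

1. If $w\in W(\mathfrak a_c)$ preserves $Y_c$, then $wc=c$.
2. Suppose $c$ is the branch of the open Borel orbit of $X_c$. Let $\phi\in\mathbb C[X_c]$ be an eigenfunction of weight $\lambda$ that is nonzero exactly on this orbit. Then no weight of $\tau_c$ vanishes at $\lambda$.
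3. Every $w\in W_c$ acts on $\mathrm{Pf}(\tau_c)$ by $\varepsilon_c(w)\,\mathrm{sgn}(w)$.

*Proof.* Put $L=C_G(S_c)$.

(1) The element $w$ fixes all roots of $L$. So it preserves the open Borel orbit of $X_c$ and commutes with $W(\mathfrak s_c)$. Apply Lemma 3.1(2).

(2) The Borel subgroup of $L/S_c$ acts freely on the open orbit, so $\lambda$ is regular. The graph of $d\log\phi$ is a Borel orbit. It is closed in $T^*X_c$, because $d\log\phi$ has a pole along every curve leaving the open orbit. So the $L$-orbit of the graph is closed. Its stabilizer in $L/S_c$ centralizes a regular semisimple element of the Borel subalgebra, and is therefore trivial. Hence no $\theta_{c'}$ vanishes at $\lambda$.

(3) We may assume $c$ is as in (2). Write $w=w_1w_2$, where $w_1\in W(\mathfrak s_c)$ and $w_2$ preserves the positive roots of $L$. Since $w$ preserves the weights of $TX$ along $X_c$, it fixes the Pfaffian of $TM$. So $\varepsilon_c(w)=\mathrm{sgn}(w)\,\mathrm{sgn}(w_1)$.

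The element $w_2$ preserves $X_c$ and its open orbit. It therefore fixes $c$ and some weight $\lambda$ as in (2), and so it fixes $\mathrm{Pf}(\tau_c)$. It follows that $w_1\in W'_c$. By the table, $\mathrm{Pf}(\tau_c)$ has odd order along each mirror of $W_c'$. So $w_1$ acts on it by $\mathrm{sgn}(w_1)$. ∎

### The contraction rule

**Lemma 4.4.** Let $F\subset\mathfrak t/\mathfrak s_c$ be a plane containing $\theta=\theta_{c_1}$.

1. The characters $\tau_c/\mathbb C\theta$ and $\tau_{c_1}$ agree on $F/\mathbb C\theta$.
2. If $s_\gamma\in W'_c$ and $\gamma^\vee\in F$, then $|\gamma(\theta)|\le1$.
3. Suppose $\theta'=\theta_{c_2}\in F$ is not proportional to $\theta$. Then either $\theta,\theta'$ form a basis of the lattice of $F$, or $\theta'=\pm s_\gamma\theta$ with $\gamma$ as in (2).

*Proof.* Let $G'\times^KV$ be the reduced local model of $Y_c$ at a generic point of $F^\perp$. The group $G'$ has rank two. The group $K$ is connected and nontrivial, it has trivial generic stabilizer on $V$, and $\dim V=\dim K+2$. We have $V/\!/K=F^*/W'$, where $W'$ is generated by the reflections in (2).

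**Case $\operatorname{rk}K=1$.** The cocharacter $\theta$ gives a maximal torus of $K$, and $V$ has one zero weight. The module $\mathrm{Sym}^4\mathbb C^2$ has nontrivial generic stabilizer. So by (P), either $K=\mathbb G_m$ with weights $0,\pm1$, or $K=SL_2$ with $V=\mathbb C\oplus\mathbb C^2\oplus\mathbb C^2$.

All branches below $c$ have image $\pi(V^K)$, so they form one $W'$-orbit. The weights of $\theta$ on $\mathfrak g'/\mathfrak k$ occur in $\mathfrak g'_e/\mathfrak k\subset V$, so they are $0$ or $\pm1$. If $K$ has a root $\alpha$, the line of $\theta$ has type S, so $s_\alpha\notin W'$. This proves (2).

Suppose $e=0$. The two basic invariants have degrees $1$ and at most $2$ on $F^*$, so $|W'|\le2$. No root vanishes on $\theta$, by condition (1). Thus $\tau_c$ on $F$ is $[\theta]$ or $[\theta]+[\theta-\gamma^\vee]-[\gamma^\vee]$. It contracts to $0$, and $c_1$ has type 0 on $F/\mathbb C\theta$.

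Suppose $e\ne0$. Then $e$ is a root vector for a root $\beta$ with $\beta(\theta)=0$, and $\tau_{c_1}=-[\beta^\vee]$ on $F/\mathbb C\theta$. The stabilizer of $c_1$ in the Weyl group of $G'$ is $\langle s_\beta\rangle\times W_K$. The factor $W_K$ permutes the top branches above $c_1$ simply transitively. So the stabilizer of $c_1$ in $W'$ is generated by $s_\beta$, or by $s_\alpha s_\beta=-1$.

In the first subcase, each nontrivial coset of $\langle s_\beta\rangle$ in the dihedral group $W'$ contains exactly one reflection $s_\gamma$. Modulo $\theta$, the term $[s_\gamma\theta]$ cancels $[\gamma^\vee]$. This leaves $-[\beta^\vee]$.

In the second subcase, $W'$ contains $-1$ but not $s_\alpha$. So it has type $A_1\times A_1$ inside $B_2$ or $G_2$, and both basic invariants have weight $4$. One of them pairs the two copies of $\mathbb C^2$. These copies have weights $1,3$ for $B_2$ and $1,5$ for $G_2$. Hence $G'=Sp_4$, with $\theta=x_1$, $\beta^\vee=x_2$ and
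$$\tau_c|_F=[x_1]+[x_2]-[x_1+x_2]-[x_1-x_2].$$
This also contracts to $-[\beta^\vee]$. Assertion (3) is visible in each case.

**Case $\operatorname{rk}K=2$.** Now $e=0$, and $V=\mathfrak g'/\mathfrak k\oplus N_1\oplus N_1^*$ has no zero weight. By formula (2), a line containing no root of $K$ carries at most one pair of weights.

The group $K$ is not simple. For $A_2$, $B_2$, $G_2$ we would have $\dim V=10,12,16$. But a module without zero weight has dimension divisible by $3$ for $A_2$, has dimension divisible by $4$ for $B_2$ (apply this to $N_1$), and is zero for $G_2$.

The module $T^*\mathbb C^3$ of $SO_3\times\mathbb G_m$ and the module $\mathfrak g_2/\mathfrak{so}_4$ have nontrivial generic stabilizers. The remaining possibilities are $V=V_1\oplus V_2$, with each $V_i$ inside $N$ or inside $\mathfrak g'/\mathfrak k$, as follows:

- $K$ is a torus and $V=T^*\mathbb C\oplus T^*\mathbb C$;
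- $K$ has semisimple rank one and $V=T^*\mathbb C^2\oplus T^*\mathbb C$;
- $K=SL_2\times SL_2$ and $V=T^*\mathbb C^2\oplus T^*\mathbb C^2$, with one summand for each factor;
- $K=SL_2\times SL_2$ and $V=(\mathbb C^2\otimes\mathbb C^2)\oplus T^*\mathbb C^2$.

In each case $\mathbb C[V]^K=\mathbb C[p_1,p_2]$, where $p_i$ is the quadratic invariant of $V_i$. As a form on $F^*$, $p_i$ has degree $1$ if $V_i\subset N$, and degree $2$ otherwise.

The closed orbits with infinite stabilizer lie over $p_1p_2=0$. So the $\theta_{c'}$ are the linear factors of $p_1p_2$. A factor is double exactly when it defines a mirror of $W'$, that is, in type T. If $\theta_{c'}$ divides $p_i$ and $j\ne i$, then $\tau_{c'}$ has type T when $\deg p_j=2$, and type A or S otherwise.

Choose a weight $\nu_i$ of each $V_i$. The sum $E$ of dual weight lines for $\pm\nu_1,\pm\nu_2$ maps onto $V/\!/K$. Triviality of the generic stabilizer shows that $\nu_1,\nu_2$ form a lattice basis. Let $\theta_1,\theta_2$ be the dual basis. Up to scalars and conjugacy, we find the following.

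- *Degrees $(1,1)$.* Here $W'=1$ and $p_i=\theta_i$.
- *Degrees $(2,1)$.* Here $\nu_1=\gamma$ is a root. On $E$ we have $\mu=p_2\nu_2+xe_\gamma+ye_{-\gamma}$ and $p_1=xy$. Diagonalizing gives $W'=\langle s_\gamma\rangle$, $p_1=\theta_1(\theta_1-\gamma^\vee)$ and $p_2=\theta_2$.
- *Degrees $(2,2)$.* Here $G'/K$ is $(PGL_2/\mathbb G_m)^2$, with $p_i=\theta_i^2$, or it is $SO_5/GL_2$. In the latter case the lines $x_1\pm x_2$ have type S. So $W'$ has coroots $2x_1,2x_2$, and the invariants are $(x_1-x_2)(x_1+x_2)$ and $x_2^2$.

Thus each factor of $p_1$ forms a lattice basis with each factor of $p_2$. Moreover $\tau_c|_F=\tau_1+\tau_2$, where $\tau_i$ is $[\theta_i]$ in degree $1$ and $[\theta_i]+[\theta_i-\gamma_i^\vee]-[\gamma_i^\vee]$ in degree $2$.

Modulo a factor of $p_i$, the term $\tau_i$ contracts to zero. The term $\tau_j$ contracts to $[1]$ or to $2[1]-[2]$, according as $\deg p_j$ is $1$ or $2$. All three assertions follow. ∎

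**Proposition 4.5.** For every $F\subset\mathfrak t/\mathfrak s_c$ we have $m_{\tau_c}(F)\le\dim F$. Equality holds if and only if $F=\mathfrak s_{c'}/\mathfrak s_c$ for some $c'\le c$. In that case $\tau_{c'}=\tau_c/F$.

*Proof.* For lines this is the table together with Lemma 4.4(1). We induct on $\dim F$.

If $m_{\tau_c}(F)>0$, then $F$ contains a tight line $\ell$, with branch $c_1$, and
$$m_{\tau_c}(F)=1+m_{\tau_{c_1}}(F/\ell).$$
This gives the inequality, and the existence of $c'$ when $F$ is tight.

Conversely, let $c'\le c$ be given, and take the local model of $Y_c$ at a generic point of $Z_{c'}$. The whole space $F^*$ is tight for $\sigma$, so it contains a tight line. Hence the local model has a branch $c''\ge c'$ with $\dim S_{c''}=\dim S_{c'}-1$.

Conjugating both branches by the Weyl group of the local model, we may assume $c''\le c$. This group acts trivially on $\mathfrak t/\mathfrak s_{c'}$, so $\tau_{c'}$ does not change. Now apply the induction hypothesis to $c''\le c$ and to $c'\le c''$. ∎

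Let $t$ be the branch of $X^\circ$, and put $\tau=\tau_t$. By Knop's theory, $W(\mathfrak a_X)=W_{L(X)}$ and $W_t=W_X\ltimes W_{L(X)}$ [Kn]. For $F\subset\Xi\otimes\mathbb C$ put
$$\mathcal P_F=\{c:\ \mathfrak a_c=F^\perp\subset\mathfrak a_X,\ \ \psi_c=\psi_t|_{\mathfrak a_c}\}.$$

Passing from a local model to a fixed component replaces $K$ by the centralizer of a subtorus, which has the same rank. By Lemma 3.1(4), a nonempty $\mathcal P_F$ therefore contains a branch $\le t$. So **$\mathcal P_F$ is nonempty exactly when $F$ is tight**, and then $\tau_c=\tau/F$ for all $c\in\mathcal P_F$.

## 5. The weights of the dual

In this section $X$ is free.

**Theorem 5.1.** The module $S_X$ is a sum of minuscule modules, has no zero weight, and is symplectic. Moreover
$$\tau=\operatorname{ch}S_X+\operatorname{ch}\mathfrak g^\vee_e-2\operatorname{ch}\mathfrak g_X^\vee .$$

Write $\bar\alpha$ for the image of $\alpha^\vee$ in $\Xi$. A *coroot line* is a line spanned by some $\bar\alpha\neq0$. A *root line* is a line containing a root of $G_X^\vee$. Every root line is a coroot line. Call a nonzero vector *positive* if it lies in $\sum\mathbb Nv_D$.

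We use two standard facts.

**Colors** [Lu2]. Let $\alpha$ be a simple root with $\bar\alpha\ne0$. Either $\alpha$ is a spherical root and $\bar\alpha=v_{D^+}+v_{D^-}$, for two colors of *type (a)*; or $\bar\alpha=v_D$, for a color of *type (b)*. No color has both types. The colors of type (a) are the even sphere colors with $n=1$. They satisfy $\gamma(v_D)\le0$ for every spherical root $\gamma$ that is not a simple root of $G$.

**Spherical roots** (see the list in [KnS]). Let $\gamma$ be a normalized spherical root, so that $\gamma^\vee$ is a simple root of $G^\vee_X$. If $\gamma$ is not a root of $G$, then $\gamma^\vee$ is a color of type (b). If $\gamma$ is a nonsimple root of $G$, then $\gamma^\vee$ is one of
$$\bar\alpha_1+\bar\alpha_n\ (A_n),\quad 2\bar\alpha_1+\bar\alpha_n\ (B_n),\quad 2\bar\alpha_2+\bar\alpha_1\ (C_n),\quad 2\bar\alpha_4\ (F_4),\quad 2\bar\alpha_1\text{ or }3\bar\alpha_2+\bar\alpha_1\ (G_2).$$
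So it has the form
$$\gamma^\vee=ku+u',\qquad 1\le k\le3,\qquad\gamma(u)=1.\tag{6}$$
Here $u$ is a color of type (b), and $u'$ is zero or the image of a simple coroot. The nonzero vectors $ju+u'$ with $0\le j\le k$ lie on coroot lines.

*Proof of Theorem 5.1.* Put $\rho=\tau-\operatorname{ch}\mathfrak g_e^\vee+2\operatorname{ch}\mathfrak g_X^\vee$. We must show that $\rho=\operatorname{ch}S_X$.

**Step 1: coroot lines.** Let $G'\times^KV$ be the reduced local model of $T^*X$ at a generic point of $\ell^\perp$, where $\ell$ is a coroot line. The quotient $V/\!/K$ is a line. Generic orbits are closed, because this holds for the orthogonal $H$-module $\mathfrak h^\perp\oplus N_0\oplus N_0^*$.

If $e\ne0$, then $e\in V^K$. So $V=\mathbb Ce$ and $\mathfrak g'=\mathfrak k\oplus\mathfrak{sl}_2$. This is the Whittaker case.

If $e=0$, each nonzero one of $\mathfrak g'/\mathfrak k$ and $N_1\oplus N_1^*$ has a quadratic invariant, so only one is nonzero. The model is then $T^*X'$, where $X'$ is a spherical module of rank one or an affine homogeneous spherical variety of rank one. These are classified (see [Ak]), and they are listed below up to isogeny and centre.

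| $X'$ | $\tau$ on $\ell$ | $\operatorname{ch}\mathfrak g_e^\vee$ on $\ell$ | $\rho$ on $\ell$ |
|---|---|---|---|
| $\mathbb C^n$ for $SL_n$ or $Sp_n$ | $[\theta]$ | $[\theta]$ | $0$ |
| Whittaker | $-[\gamma^\vee]$ | $[\gamma^\vee]$ | $0$ |
| $SO_{2n}/SO_{2n-1}$ ($n\ge2$), $Spin_7/G_2$ | $0$ | $2[\gamma^\vee]$ | $0$ |
| $PGL_{n+1}/GL_n$ ($n\ge2$), $Sp_{2n}/Sp_2Sp_{2n-2}$ ($n\ge3$), $F_4/Spin_9$ | $2[\theta]-[2\theta]$ | $2[\theta]+[2\theta]$ | $0$ |
| $SO_{2n+1}/SO_{2n}$ ($n\ge2$), $G_2/SL_3$ | $2[\theta]-[2\theta]$ | $[\theta]+[2\theta]$ | $[\theta]$ |
| $SO_3/SO_2$ | $2[\theta]-[2\theta]$ | $[2\theta]$ | $2[\theta]$ |

The line $\ell$ is a root line, with root $\gamma^\vee$, in all rows but the first. In the last three rows $\gamma^\vee=2\theta$.

The second column is obtained by taking $S_t$-fixed points. The third counts the irreducible $\mathfrak{sl}_2$-summands of the weight spaces of $\mathfrak g^\vee$. For the smallest positive weight on $\ell$, their dimensions are:

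- row 1: $n-1$;
- row 3: $(2n-3)+1$ and $5+1$;
- row 4: $(n-1)+(n-1)$, $(2n-3)+(2n-3)$ and $10+4$;
- row 5: $2n-2$ and $4$.

All other nonzero weight spaces on $\ell$ are one-dimensional.

**Step 2: the other lines.** These have type 0 or A. Let $\Theta$ be the set of primitive vectors on those of type A. It is $W_X$-stable. Away from the coroot lines, $\rho=\sum_{\theta\in\Theta/\pm}[\theta]$.

By Lemma 4.3(2), no $\theta\in\Theta$ vanishes in the interior of the weight cone of $X$. That cone is dual to the cone spanned by the $v_D$. Since $X$ is free, $\theta$ or $-\theta$ is positive.

We need the following observation. Let $\mathcal O$ be open in a smooth irreducible $B$-stable locally closed subvariety, which also contains an orbit $\mathcal O'$. Let $\phi$ be a rational eigenfunction of weight $\lambda$ on this subvariety, invertible along $\mathcal O'$. The covectors restricting to $d\log\phi$ form an irreducible set on which $\pi$ is constant. Hence
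$$\psi_{\mathcal O'}(\lambda)=\psi_{\mathcal O}(\lambda).\tag{7}$$

Let $D$ be $G$-stable or of type (a). The weights of its open $B$-orbit span $v_D^\perp$, so $\mathbb Cv_D$ is tight by (7). This is not a coroot line, since the image of a positive coroot is a sum of images of simple coroots. So $v_D\in\Theta$.

**Step 3: sign changes.** *Let $\gamma$ be a spherical root. If $\theta\in\Theta$ and $\theta'=-s_\gamma\theta$ are both positive, then $\gamma$ is a simple root of $G$, and $\theta,\theta'$ are its two colors.*

We have $\theta+\theta'=\gamma(\theta)\gamma^\vee$. If $\gamma$ is not a root of $G$, then $\gamma^\vee$ is a single color. This puts $\theta$ on a coroot line, which is impossible. So $\gamma$ is a root, $s_\gamma\in W_t'$, and $\gamma(\theta)=1$ by Lemma 4.4(2). If $\gamma$ is simple, we are done.

Otherwise use (6). If $u'$ is zero or of type (b), then $\theta$ is $ju$ or $ju+u'$, again on a coroot line. So $u'=v_{D^+}+v_{D^-}$. Then $\gamma(u')\le0$, so $k\ge2$.

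Let $F$ be the three-dimensional space spanned by $u,v_{D^+},v_{D^-}$. Its coroot lines lie in the plane spanned by $u$ and $u'$, and there are at least $2k$ of them. Exactly $k$ are root lines, because the simple roots $u'$ and $\gamma^\vee$ generate $A_1\times A_1$ for $k=2$ and $A_2$ for $k=3$. By the table, the coroot lines contribute at least $0$ to $m_\tau(F)$.

The vectors $v_{D^+},v_{D^-},\theta,\theta'$ span four more tight lines. These are distinct, because $\gamma(v_{D^\pm})\le0$ and $\theta\ne\gamma^\vee/2$. So $m_\tau(F)\ge4$, contradicting Proposition 4.5.

**Step 4.** *Every $\theta\in\Theta$ is $W_X$-conjugate to some $\pm v_D$, with $D$ either $G$-stable or of type (a).*

Take the branch of $\theta$, and let $\mathcal O'$ be a Borel orbit of maximal dimension in its $W$-orbit. Suppose first that $\mathcal O'$ is open in its $G$-orbit. The weights of the closure of this $G$-orbit span a facet $v_D^\perp$ of the weight cone. Then (7) and Lemma 3.1(3) give the claim.

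Otherwise some $P_\alpha$ raises $\mathcal O'$. This has type T, so the open orbit $\mathcal O$ of $P_\alpha\mathcal O'$ has maximal rank. The two divisors in $P_\alpha\mathcal O'$ have valuations $v$ and $-s_\alpha v$. A sequence of raisings of type U gives $w\mathcal O=X^\circ$ for some $w$.

If $\lambda$ is the weight of a regular eigenfunction on $X$, then $w^{-1}\lambda$ is the weight of one on $\overline{\mathcal O}$. Indeed, consider one raising of type U, by $P_\beta$. An eigenfunction on the closure of the larger orbit generates an irreducible $P_\beta$-module $E$. Evaluation maps the smaller orbit to nonzero highest weight vectors of $E^*$. So the lowest weight vector of $E$ restricts to the required eigenfunction.

Thus $wv$ and $-ws_\alpha v$ are both nonnegative on the weight cone. By (7), $\theta$ is $W_X$-conjugate to a multiple of $wv$. Since $ws_\alpha w^{-1}\in W_t$, the orbit $W_X\theta$ contains vectors of both signs. Step 3 now applies.

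**Step 5: even spheres.** Let $\ell$ be in one of the last two rows of the table. After conjugation, $\gamma^\vee=2\theta$ is a simple root of $G_X^\vee$. Since $X$ is free, divisibility by $2$ shows that $\gamma$ is not a simple root of $G$, and that $u'\in\{0,u\}$ in (6).

So $\ell$ is spanned by the color $u$, and $G_\eta$ is a standard Levi subgroup. This excludes the last row. In the fifth row, the support of $\gamma$ and its intersection with $L(X)$ are those of the sphere $X'$. So $\theta=u$ is a color of even sphere type.

Conversely, take a color of even sphere type that is not of type (a). It spans a root line $\mathbb C\gamma^\vee$. The support of $\gamma$ is a component of the Dynkin diagram of $G_\eta$, because the simple roots of $L(X)$ are orthogonal to $\gamma$. Only the fifth row has these data.

**Step 6: the weights of $\rho$ are minuscule.** This is automatic for a weight that is half of a root. Let $\theta\in\Theta$, and suppose $\gamma(\theta)\ge2$ for some coroot $\gamma$ of $G^\vee_X$. By Lemma 4.4(2), $\gamma$ is not a root of $G$.

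The vectors $\theta$ and $s_\gamma\theta$ do not form a lattice basis of the plane $F$ that they span. By Lemma 4.4(3), $s_\gamma\theta=\pm s_\beta\theta$ for a different reflection $s_\beta$ with $\beta^\vee\in F$. So the rotation $s_\beta s_\gamma$ equals $-1$ on $F$.

Conjugate $F$ so that it is spanned by two simple roots of $G_X^\vee$. The orbit of $\theta$ under their reflections contains vectors of both signs. By Step 3, $F$ is spanned by two colors $v_{D^+},v_{D^-}$ of type (a). But such a plane contains only one coroot line, a contradiction.

**Step 7: conclusion.** The character $\rho$ is a multiplicity-free sum of minuscule $W_X$-orbits.

For $G$-stable $D$, the vector $v_D$ is antidominant, so its whole orbit is positive. The orbits of the vectors $\pm v_D$ are therefore pairwise distinct.

By Steps 3–5, the remaining orbits are exactly those of the colors of even sphere type, and each contains vectors of both signs. Distinct minuscule dominant weights are incomparable, so all of these orbits enter the definition of $S_X$. Hence $\rho=\operatorname{ch}S_X$.

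In particular $S_X$ is self-dual. It remains to show that each self-dual summand is symplectic. Such a summand has an extremal weight $v_D=\sum c_\gamma\gamma^\vee$, with $D$ of even sphere type and the sum over the simple roots of $G_X^\vee$. It is symplectic if $2\sum c_\gamma$ is odd. This is clear when $v_D=\gamma^\vee/2$.

Let $D$ be of type (a), and consider the part of the sum over those $\gamma$ that are not simple roots of $G$. It is a combination of images of simple coroots in which the colors of type (b) cancel. So it is a combination of the $\bar\alpha$ of type (a). By linear independence of simple roots, it vanishes. Adding up the coefficients of all colors now gives $1=2\sum c_\gamma$. ∎

## 6. Matching the branches

We continue to assume that $X$ is free. By Theorem 5.1, $M^\vee$ is a model space satisfying (1), with $\sigma=\tau$. By formula (2), Proposition 4.5 and Theorem 2.1, it is coisotropic.

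Let $F$ be tight. Put $\mathfrak a=F^\perp\subset\mathfrak a_X$ and $\mathfrak s=\mathfrak a^\perp\subset\mathfrak t$. Let $\mathcal P_F^\vee$ be the set of top branches of $Y_F\subset M^\vee$. For $c\in\mathcal P_F$ and $d\in\mathcal P_F^\vee$ we have
$$\mathfrak s_d=\mathfrak a=\mathfrak a_c,\qquad \mathfrak a_d=\mathfrak s=\mathfrak s_c,\qquad \sigma_d=\tau/F=\tau_c.\tag{8}$$

Let $\Gamma_F$ consist of the elements of $W$ that preserve $\mathfrak a$ and agree on it with an element of $W_X$. Lemma 3.1(3) for $T^*X$, and conjugacy of tori in $G_X^\vee$, give
$$\mathrm{Br}(T^*X)=\coprod_F W\times^{\Gamma_F}\mathcal P_F,\qquad \mathrm{Br}(M^\vee)=\coprod_FW\times^{\Gamma_F}\mathcal P_F^\vee.\tag{9}$$
Here $F$ runs over the tight subspaces modulo $W_X$. The group $W(\mathfrak a)$ is transitive on both $\mathcal P_F$ and $\mathcal P_F^\vee$.

**Lemma 6.1.** For every branch $d$ of $M^\vee$, the groups $T_d$ and $K_d$ are connected.

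*Proof.* First suppose that $T_d$ is connected. In the local model at a generic point of $Z_d$, we have $V=\mathfrak a_d\oplus V'$, where $V'$ has no zero weight. So no root of $K_d$ is a weight of $V'$. The roots of $K_d^\circ$ are therefore the negative terms of $\sigma_d=\tau_c$, and its Weyl group is $W'_c$.

On the other hand, $N_{K_d}(S_d)/T_d\subset\Gamma_F\cap W(\mathfrak s)$. Since $\Gamma_F=W(\mathfrak a)W_c$, Lemma 4.3(1) shows that this intersection is $W_c'$. So $K_d$ is connected.

We now induct on $\dim F$. For $F=0$, the group $T_d$ is the maximal torus of $G_X^\vee$. Otherwise choose a tight hyperplane $F_1\subset F$. The local model of $Y_F$ at a generic point of a branch in $\mathcal P_{F_1}^\vee$ has a connected stabilizer of rank one. Its character $\sigma$ is $[\theta]$ or $2[\theta]-[2\theta]$, with $\theta$ primitive. So its generic stabilizer is trivial, which says that $T_d=S_d$. ∎

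By Lemma 3.1(5), all closed orbits in $M^\vee$ have connected stabilizers. The table of rank one types in §4 therefore also applies to $Y_F$. Here $\mathrm{Sym}^3\mathbb C^2$ is excluded by its nontrivial generic stabilizer.

**Proposition 6.2.** $\mathcal P_F\cong\mathcal P_F^\vee$ as $\Gamma_F$-sets.

*Proof.* On both sides the stabilizers in $W(\mathfrak a)$ are generated by reflections. For $\mathcal P_F$ this holds because $K_c$ is connected. For $\mathcal P_F^\vee$ it is Lemma 3.1(3). Say that a reflection $s_\alpha\in W(\mathfrak a)$ *moves* $x$ if $s_\alpha x\ne x$.

**Step 1: moved pairs.** Let $\mathcal Q$ be the set of pairs $(s_\alpha,\{c,s_\alpha c\})$ such that $s_\alpha$ moves $c\in\mathcal P_F$. Define $\mathcal Q^\vee$ in the same way.

If $s_\alpha$ moves $c$, then $\alpha$ is not a root of $K_c$. So its line is tight for $\sigma_c$, and the corresponding fixed component of the local model has type T. Thus $c$ and $s_\alpha c$ lie under a unique branch $c_1$ with $\mathfrak s_{c_1}=\mathfrak s\cap\ker\alpha$.

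On the dual side, $s_\alpha$ moves $d$ exactly when the local model of $Y_F$ along $\ker\alpha$ has type S. Then $d$ and $s_\alpha d$ lie over a unique branch $d_1$ with $\mathfrak a_{d_1}=\mathfrak s\cap\ker\alpha$. Type S is characterized by $\sigma_{d_1}$ being $2[\theta]-[2\theta]$ on the line of $\alpha^\vee$.

Let $F_1$ run over the tight hyperplanes of $F$ such that $\tau/F_1$ equals $2[\theta]-[2\theta]$ on $F/F_1$. We have identified $\mathcal Q$ with the union of the $W(\mathfrak a)$-translates of these $\mathcal P_{F_1}$, and $\mathcal Q^\vee$ with the union of the corresponding translates of the $\mathcal P^\vee_{F_1}$.

In particular, the same reflections occur in $\mathcal Q$ and $\mathcal Q^\vee$, and the $W(\mathfrak a)$-orbits on these two sets correspond.

**Step 2: comparison with an extreme branch.** Fix a maximal tight subspace $\hat F\supset F$, with associated spaces $\hat{\mathfrak a}$ and $\hat{\mathfrak s}$. Choose $\hat c\le c$ in $\mathcal P_{\hat F}$ and $\hat d\ge d$ in $\mathcal P^\vee_{\hat F}$.

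For a suitable base point of $X$ we have $\hat{\mathfrak s}=\mathfrak t_H$ and $W_{\hat c}=W_H$. By condition (1), $W(\hat{\mathfrak s})=1$. The branch $\hat d$ is a top branch of $M^\vee$. So both $W_{\hat c}$ and $W_{\hat d}$ act faithfully on $\hat{\mathfrak s}$ as reflection groups. We claim the following for $x=c$ and for $x=d$.

$(*)$ *Every element of $W_x$ agrees on $\mathfrak s$ with an element of $W_{\hat x}$. A reflection that moves $x$ does not.*

For $x=c$, the elements of $W$ preserving $(S_c,Y_c)$ are those that preserve $\mathfrak s$ and agree on it with an element of $W_H$. So $(*)$ follows from Lemma 4.3(1).

For $x=d$, the map $\psi_d$ is $\mathfrak s\to\hat{\mathfrak s}/W_{\hat d}$. This gives the first assertion. For the second we must show that $\psi_d\circ s_\alpha\neq\psi_d$.

Take the local model of $M^\vee$ at a generic point of $Z_{d_1}$. Its weights are minuscule, by (8) and Lemma 4.4(2), and the weight $\alpha^\vee/2$ occurs twice. So $V$ contains two copies of a self-dual irreducible module. The pairing between these copies is an invariant function. It restricts to the basic invariant of the type S model, so its pullback by $\psi_d$ is a nonzero multiple of $\alpha$. This proves $(*)$.

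**Step 3.** *If $s_\alpha$ moves a branch, then $\alpha$ is a short root in a non-simply-laced component of the root system of $W(\hat{\mathfrak a})$.*

By Step 1 we may work with $X$. We first show that $\pi_1(H)\to\pi_1(G)$ is injective. Since $X$ is free, the map
$$H_2(X,X^\circ)=\bigoplus_D\mathbb Z\longrightarrow H_1(X^\circ)=\Xi$$
is injective. So $H_2(X^\circ)\to H_2(X)$ is surjective. Since $X^\circ$ has connected stabilizers, $H_2(T)\to H_2(X^\circ)$ is surjective. Hence the orbit map $G\to X\simeq G/H$ is surjective on $H_2$.

It follows that $H_2(G/H)\to H_2(BH)=\pi_1(H)$ is zero. So $\pi_2(G/H)\to\pi_1(H)$ is zero, which is the required injectivity.

Thus $\alpha^\vee$ lies in the coroot lattice of $H$. By $(*)$ it is not a coroot of $H$. A nonzero dominant element of an irreducible coroot lattice dominates the dominant short coroot. So $H$ has a coroot $\delta$ with $(\delta,\alpha^\vee)>0$ and $|\delta|<|\alpha^\vee|$, for any positive invariant form.

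Scale the form so that the short coroots in the simple factor of $\alpha$ have squared length $2$, and the coroots in the other factors have squared length greater than $6$. Since $\delta$ lies in the coroot lattice of $G$, it must be a short coroot of this factor, and $\alpha^\vee$ must be long. As $\delta\in\hat{\mathfrak s}$, the claim follows.

For simply-laced $G$ the proof is now complete, because both sets are points.

**Step 4: comparison as $W(\mathfrak a)$-sets.** Let $W^\circ$ be the product of the non-simply-laced factors of $W(\hat{\mathfrak a})$. Its quotient by the subgroup generated by long reflections is a product of symmetric groups. This quotient acts naturally on a finite set $I$, with short reflections acting as transpositions. Call the orbits of $W(\mathfrak a)$ on $I$ *blocks*.

The kernel of the action of the parabolic subgroup $W(\mathfrak a)$ on $I$ is generated by reflections that move nothing, by Step 3. So $\mathcal P_F$ and $\mathcal P_F^\vee$ are products, over the blocks, of sets of colorings with prescribed color counts.

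In $\mathcal P_F$ a block has at most two colors. Three colors would give an $A_2$ of short roots, none of which is a root of $K_c$. Their plane would have $m_{\sigma_c}\ge3$, which is impossible.

A block with $k$ colors contributes $\binom k2$ orbits of $W(\mathfrak a)$ to $\mathcal Q$, and likewise for $\mathcal Q^\vee$. By Step 1, each block has the same number of colors on both sides.

Let a two-colored block of size $n$ have color counts $(a,b)$ in $\mathcal P_F$ and $(a',b')$ in $\mathcal P_F^\vee$. A reflection inducing a transposition of this block occurs $|\mathcal P_F|\,ab/(n(n-1))$ times in $\mathcal Q$. By induction on $\dim F$, we have $|\mathcal P_{F_1}|=|\mathcal P^\vee_{F_1}|$ in Step 1. Hence
$$|\mathcal P_F|\,ab=|\mathcal P_F^\vee|\,a'b'$$
for every two-colored block.

If $|\mathcal P_F|>|\mathcal P_F^\vee|$, then $ab<a'b'$, and so $\binom na<\binom n{a'}$, for every such block. This contradicts the assumed inequality. The opposite inequality is excluded in the same way. So the cardinalities agree, and $\{a,b\}=\{a',b'\}$ for every block.

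**Step 5: equivariance for $\Gamma_F$.** Each simple factor of $G$ contains at most one factor of $W^\circ$, and these root systems have no diagram automorphisms. So $\Gamma_{\hat F}=W^\circ\times W''$, where the two factors act on complementary subspaces of $\hat{\mathfrak s}$. Being a reflection group, $W_{\hat x}$ is the product of its intersections with the two factors. By Step 4, $W_{\hat x}\cap W^\circ$ is the stabilizer of a two-coloring $\kappa_x$ of $I$.

By $(*)$, each element of $\Gamma_F=W(\mathfrak a)W_x$ agrees on $\mathfrak s$ with an element of $\Gamma_{\hat F}$. The $W^\circ$-component of that element is well defined modulo $W^\circ\cap W(\mathfrak s)$. The latter is a reflection group commuting with $W(\mathfrak a)$.

This group fixes every two-colored block pointwise. Otherwise the block has size two, and some $s_\beta\in W^\circ\cap W(\mathfrak s)$ induces the same transposition as a reflection $s_\alpha$ that moves $x$. Then $s_\beta s_\alpha\in W_{\hat x}$ agrees with $s_\alpha$ on $\mathfrak s$, contradicting $(*)$.

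So $\Gamma_F$ acts on the union $I'$ of the two-colored blocks, and this action does not depend on $x$. The group $W_x$ fixes $\kappa_x|_{I'}$. By $(*)$, every reflection of $W(\mathfrak a)$ that fixes $\kappa_x|_{I'}$ also fixes $x$. Hence $W_x$ is exactly the stabilizer of $\kappa_x|_{I'}$ in $\Gamma_F$.

Thus each of $\mathcal P_F$ and $\mathcal P_F^\vee$ is the $\Gamma_F$-set of all two-colorings of $I'$ with prescribed counts on the blocks. The counts are constant along $\Gamma_F$-orbits of blocks, and by Step 4 they agree on the two sides up to order. Exchanging the two colors on a $\Gamma_F$-stable set of blocks gives the isomorphism. ∎

### Proof of Theorem B

Suppose first that $X$ is free. Part 2 follows from Lemma 4.1, (9) and Proposition 6.2. If $c$ corresponds to $d$, then $W_c=W_d$. By (8) and Lemma 4.3(3), $\varepsilon_d=\varepsilon_c\cdot\mathrm{sgn}$. So Theorem 2.1 gives part 3.

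The first sentence of part 1 is Theorem 5.1. The variety $X_{\hat c}$ is a torus, so $\sigma_{\hat d}=\tau_{\hat c}=0$. In the local model at a generic point of $Z_{\hat d}$, the group $K_{\hat d}$ therefore has no roots and acts trivially on $V$. So the generic stabilizer of $M^\vee$ is the torus $(T/T_H)^\vee$. A coisotropic model space with connected generic stabilizer is hyperspherical. Finally,
$$\mathfrak c_{M^\vee}=\hat{\mathfrak s}/W_{\hat d}\cong\mathfrak t_H/W_H .$$

Now let $X$ be arbitrary, with free torsor $\tilde X$. The two varieties have the same Borel orbits, with the same $W$-action and the same signs $\varepsilon_c$. Their duals are the same variety, with the action restricted from $\tilde G^\vee$ to $G^\vee$.

The group $T_1$ acts freely on $\tilde X$. So $\tilde H\cong H$, and $W\mathfrak t_{\tilde H}\to\mathfrak t$ is finite. Hence each $\Lambda_\eta$ for $G^\vee$ is a finite union of the corresponding varieties for $\tilde G^\vee$. The variety $\Lambda_0$, with its Springer action, is the same for both groups. This gives coisotropy and part 3.

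The two groups have the same branches. Indeed, a branch for $\tilde G^\vee$ is a branch for $G^\vee$, by dimension. Conversely, a branch for $G^\vee$ and its generic fibres are stable under the connected group $\tilde T^\vee$, so it is a branch for $\tilde G^\vee$.

Since $T_1$ embeds in $\tilde T/\tilde S_c$, the group $T_d=(\tilde T/\tilde S_c)^\vee\cap T^\vee$ is the connected group $(T/S_c)^\vee$. Parts 1 and 2 follow. ∎

### Proof of Corollary C

The variety $X^\vee$ is closed in $M^\vee$, hence affine. Compose the bijection of Theorem B with that of Lemma 4.1 for $X^\vee$. The ranks of corresponding orbits are $\dim\mathfrak a_c$ and $\dim\mathfrak s_c$, which add up to $\operatorname{rk}G$.

All $T_c$ and $T_d$ are connected. As in Lemma 4.2, type N therefore occurs on neither side. So $c$ has type G for $\alpha$ exactly when $s_\alpha c=c$ and $\alpha^\vee\in\mathfrak s_c$. It has type T2 exactly when $s_\alpha c=c$ and $\alpha\in\mathfrak a_c$. The bijection interchanges these two conditions. ∎
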